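\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,booktabs}
\usepackage[T1]{fontenc}
\usepackage[textwidth=16cm,textheight=23cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diag}{diag}
\newcommand{\bHom}{\overline{\Hom}}
\newcommand{\kk}{\Bbbk}
\newcommand{\KK}{\mathbb K}
\newcommand{\MM}{\mathbb M}
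\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\kz}{\kk[[z]]}

\begin{document}

\title{The number of components of Quot schemes and varieties of commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in characteristic zero, for every fixed $n\ge 4$, the variety of $n$-tuples of commuting $d\times d$ matrices has $2^{\Theta(d^2)}$ irreducible components. B\'ezout's bound is thus attained up to the constant in the exponent. In fact a single component of the variety of commuting quadruples can have this many Galois conjugates. The same count holds for Quot schemes of points whose rank is proportional to the degree. The proof turns rigid modules over an arbitrary finitely presented ring into components of the variety of commuting quadruples, increasing the size only by a constant factor.
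\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $C_n(\MM_d)$ be the variety of $n$-tuples of commuting $d\times d$ matrices. Its points are $d$-dimensional modules over a polynomial ring with a chosen basis, so its irreducible components are the generic types of such modules. There is one component for $n\le 2$~\cite{MT} and there are several for $n,d\ge 4$~\cite{Gur}. Jelisiejew and \v Sivic~\cite{JS} listed all of them for $d\le 7$ and found at most $13$. For large $d$ their table records only that the number is large. In this article we find its order of growth.

\begin{maintheorem}\label{thm:A}
Let $\kk$ be an algebraically closed field of characteristic zero. There is a constant $c>0$ such that for all $n\ge 4$ and $d\ge 4$ the number $\nu(n,d)$ of irreducible components of $C_n(\MM_d)$ satisfies
\[
2^{cd^2}\ \le\ \nu(n,d)\ \le\ 2^{nd^2}.
\]
\end{maintheorem}

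The upper bound holds for every subset of $\Aff^{nd^2}$ cut out by quadrics. By this measure, the commutator equations for four matrices are as complicated as any system of quadrics in a comparable number of unknowns. The classical way to produce many components is to take direct sums of elementary ones~\cite{Iar}, \cite[\S4.4]{JS}. Applied to the known families, it gives bounds of partition type. We know of no earlier lower bound that is even exponential in $d$.

The components listed in~\cite{JS} are all defined over $\mathbb Q$. We deduce Theorem~\ref{thm:A} from the fact that for large $d$ this fails about as badly as the upper bound allows.

\begin{maintheorem}\label{thm:B}
Let $\kk$ be as above. There is a constant $c>0$ such that for all large $d$ the variety $C_4(\MM_d)$ has a component whose field of definition has degree at least $2^{cd^2}$ over $\mathbb Q$. For infinitely many $d$ this component can be chosen elementary.
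\end{maintheorem}

The result carries over to the Quot scheme $\Quot_r^d(\Aff^n)$ of degree $d$ quotients of a free module of rank $r$.

\begin{corollary}\label{cor:quot}
There is a constant $c>0$ such that $\Quot_r^d(\Aff^n)$ has at least $2^{c\min(r,d)^2}$ components whenever $n\ge4$ and $\min(r,d)$ is large. In particular, for fixed $n\ge 4$ and $\epsilon>0$, it has $2^{\Theta(d^2)}$ components in the range $r\ge\epsilon d$.
\end{corollary}

It also bears on border rank. A tensor in $\kk^5\otimes\kk^d\otimes\kk^d$ whose first slice is the identity satisfies Strassen's equations exactly when its other four slices commute~\cite[Lemma~2.6]{LM}. Hence the secant variety is one of at least $2^{cd^2}$ components of the zero set of these equations.

The closest earlier results are universality theorems in the style of Mn\"ev and Vakil~\cite{Mn,Vak}. Jelisiejew~\cite{Je2} proved Murphy's Law up to retraction for the Hilbert scheme of points of $\Aff^{16}$. Farkas, Pandharipande and Sammartano~\cite{FPS} found irrational components of the Hilbert scheme of points of $\Aff^{12}$. In those constructions the degree may be as large as one likes. For Theorem~\ref{thm:A} we must fit a system of equations in about $m^2$ unknowns into a module of degree $O(m)$, and we have only four variables. The proof has three steps.
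\begin{enumerate}
\item To a graded $\kk[s,t]$-module $L$ we attach a module $\sigma L$ on the cone $y_1y_4=y_2y_3$ in $\Aff^4$. For suitable $L$ it has trivial negative tangents. The directions in which $\sigma L$ can leave the cone are triples of endomorphisms of $L$. The cyclic example $L=\kk[s,t]/(s^\ell,t^\ell)$ gives an algebra studied by Satriano and Staal~\cite{SS}, and a quadric plays a similar role in~\cite{Je2}.
\item We choose $L$ and a triple of its endomorphisms so that every nearby triple still determines a prescribed rigid module over a finitely presented ring, up to a small ambiguity. A dimension count on a normal cone turns this into a component.
\item We write down a fixed system of matrix equations which for $m\times m$ matrices reduces modulo $3$ to a tower of $m^2$ square roots.
\end{enumerate}
The first step relies on the Bia\l ynicki-Birula method of~\cite{Je1} and~\cite[\S5]{JS}. The second uses von Staudt's constructions and a standard embedding of module categories~\cite{Bre}.

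Our constant $c$ is very small, and we make no attempt to optimize it. The method says nothing about triples. Both the growth of $\nu(3,d)$ and the smallest $d$ with $\nu(3,d)>1$, asked for in~\cite{JS,Je3}, are left open here.

Section~\ref{sec:prelim} collects the facts that we quote. The three steps are carried out in Sections~\ref{sec:cone}, \ref{sec:transfer} and~\ref{sec:many}, and the last of these ends with the proofs of the main theorems.

\section{Notation}

\begin{center}
\begin{tabular}{@{}ll@{}}
Symbol & Meaning\\ \midrule
$\kk$ & an algebraically closed field of characteristic zero\\
$\KK$ & an algebraic closure of $\kk((z))$\\
$S$, $Q$, $R$ & $S=\kk[y_1,\ldots,y_4]$, \ $Q=y_1y_4-y_2y_3$, \ $R=S/(Q)$\\
$A$, $B$ & $A=\kk[u,v]$, \ $B=\kk[s,t]$; we write $\PP^1=\operatorname{Proj}B$\\
$V$, $F$ & a vector space of dimension $r$ and the free module $F=S\otimes V$\\
$H$ & the scheme of graded quotients of $F$ of degree (that is, dimension) $d$\\
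$\ell$ & an integer $\ell\ge5$, the degree of the relations of our $B$-modules
\end{tabular}
\end{center}
A subscript on a graded module or on a space of homomorphisms denotes a graded piece.

\section{Preliminaries}\label{sec:prelim}

\subsection{Components}\label{ssec:comp}
Field automorphisms of $\kk$ permute the irreducible components of any scheme defined over $\mathbb Q$. The images of a component are its \emph{conjugates}, and their number is the degree of its field of definition. We speak of conjugates of modules and of quiver representations in the same sense.

We use two facts from~\cite{JS}. First, the components of $\Quot_r^d(\Aff^n)$ correspond bijectively to those components of $C_n(\MM_d)$ that contain a module with at most $r$ generators~\cite[\S3.4]{JS}. This correspondence is induced by morphisms defined over $\mathbb Q$. Second, given components of $C_n(\MM_d)$ and $C_n(\MM_{d'})$, the tuples similar to direct sums of their members are dense in a component of $C_n(\MM_{d+d'})$, the \emph{concatenation}~\cite[\S4.4]{JS}. A component is \emph{elementary} if each of its modules is supported at one point.

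\begin{lemma}\label{lem:easy}
We have $\nu(n,d)\le 2^{nd^2}$. For fixed $r$ and $d$, the number of components of $\Quot_r^d(\Aff^n)$ is nondecreasing in $n$. Taking $r=d$, so is $\nu(n,d)$.
\end{lemma}
\begin{proof}
For a closed subset of affine space consider the sum of $2^{\dim Z}\deg Z$ over its components $Z$. By B\'ezout's theorem, intersecting with a quadric does not increase this sum. This gives the bound.

Let $Z$ be a component of $C_n(\MM_d)$ and let $\mathbf x\in Z$ be an $r$-generated tuple lying on no other component. Choose a component $Z'$ of $C_{n+1}(\MM_d)$ through $(\mathbf x,0)$. Forgetting the last matrix maps $Z'$ onto an irreducible set containing $\mathbf x$, and $Z$ is the only component containing this set. So $Z'$ determines $Z$.
\end{proof}

\subsection{Bia\l ynicki-Birula decomposition}
From now on $n=4$ and $\Quot=\Quot_r^d(\Aff^4)$. The tangent space to $\Quot$ at $M=F/K$ is $\Hom_S(K,M)$. The scheme $H$ is the fixed locus of the scaling action. For $M\in H$ the four partial derivatives are independent elements of $\Hom_S(K,M)_{-1}$. The module $M$ has \emph{trivial negative tangents} if they span $\Hom_S(K,M)_{<0}$. By semicontinuity this is an open condition on $H$.

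By~\cite[\S5]{JS} there is a scheme $\Quot^+$ whose $\kk$-points are the quotients supported at the origin. It comes with a limit morphism $\pi\colon\Quot^+\to H$, which is the identity on graded quotients. If $M$ has trivial negative tangents, then the translation map $\Aff^4\times\Quot^+\to\Quot$ is an open immersion near $(0,M)$.

\begin{lemma}\label{lem:BB}
Let $Y$ be a component of $H$ that contains a module with trivial negative tangents. Then $\Quot$ has an elementary component with at least as many conjugates as $Y$.
\end{lemma}
\begin{proof}
Choose $M\in Y$ with trivial negative tangents and on no other component of $H$. Let $Z^+$ be a component of $\Quot^+$ through $M$. The image of $\Aff^4\times Z^+$ is dense in an elementary component $Z$ of $\Quot$. The set $\pi(Z^+)$ is irreducible and contains $M$. So if we translate a general point of $Z$ to the origin and apply $\pi$, we land in $Y$ and in no other component of $H$. Hence every automorphism of $\kk$ that fixes $Z$ also fixes $Y$.
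\end{proof}

\subsection{Arcs and normal cones}\label{ssec:arcs}
By Chevalley's theorem, a condition written with polynomial equations and quantifiers defines a constructible set, compatibly with extensions of algebraically closed fields. A constructible subset $\mathcal U$ of a variety is a neighbourhood of a point $x$ as soon as every $\kz$-point centred at $x$ gives a $\KK$-point of $\mathcal U$. Indeed, otherwise some curve through $x$ lies generically in the complement of $\mathcal U$.

Let $\zeta$ be a morphism from a scheme of finite type to a vector space, and let $Y$ be an irreducible closed subvariety of the source. The \emph{normal cone} $C(Y)$ is the fibre over $\lambda=0$ of the closure of
\[
\{(y,\ \zeta(y)/\lambda,\ \lambda)\ :\ y\in Y,\ \lambda\ne0\},
\]
see~\cite[\S5.1]{Ful}. We regard it as a closed set. Every component of $C(Y)$ has dimension $\dim Y$, and $Y\subset Y'$ implies $C(Y)\subset C(Y')$. If $\gamma$ is a curve in $Y$ with $\zeta(\gamma(\lambda))=\lambda\xi+O(\lambda^2)$, then $(\gamma(0),\xi)\in C(Y)$.

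\section{Structural results on modules near the quadric cone}\label{sec:cone}

\subsection{Pure modules}
The substitution $(y_1,y_2,y_3,y_4)=(us,ut,vs,vt)$ identifies $R$ with $\bigoplus_i A_i\otimes B_i$. For a graded $B$-module $L$ put
\[
\sigma L=\bigoplus_i A_i\otimes L_i .
\]
Then $\sigma$ is an exact functor to graded $R$-modules, and $\sigma(B\otimes V)=R\otimes V$.

\begin{definition}
A graded quotient $L$ of $B\otimes V$ is \emph{pure} if it has a resolution
\[
0\to B(-2\ell)^{r}\to B(-\ell)^{2r}\to B\otimes V\to L\to0 .
\]
\end{definition}

A pure module has Hilbert series $r(1+T+\cdots+T^{\ell-1})^2$, and its socle lies in degree $2\ell-2$. Consequently $\sigma L$ is a quotient of $F$ of degree $d=\ell^3r$.

The module $L$ is determined by its $2r$-dimensional space of relations $W\subset B_\ell\otimes V$. Such a subspace defines a pure module exactly when $B_{\ell-1}\otimes W\to B_{2\ell-1}\otimes V$ is bijective. Indeed, in that case $L$ has finite length, so its second syzygy module is free of rank $r$, and the degrees of its generators are at least $2\ell$ and add up to $2\ell r$. Thus pure modules form an open subset $G$ of a Grassmannian.

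\begin{example}\label{ex:pure}
Let $T_1\in B_\ell\otimes\End V$ be congruent to $s^\ell$ modulo $t$. Then $T_1$ is injective on $(B/t^\ell)\otimes V$, so the Koszul complex shows that the cokernel of $(T_1,t^\ell)$ is pure. For $r=1$ and $T_1=s^\ell$ we get the algebra $\sigma L=S/\bigl((y_1,y_3)^\ell+(y_2,y_4)^\ell+(Q)\bigr)$ of~\cite{SS}.
\end{example}

\subsection{Tangent spaces}

\begin{lemma}\label{lem:D}
Let $L$ be pure, $M=\sigma L$ and $D=\sigma(B(-\ell))$. Then
\[
\Hom_R(D,M)_{<0}=0,\qquad \Hom_R(D,M)_0\simeq L_\ell,\qquad \Ext^1_R(D,M)_0=0 .
\]
\end{lemma}
\begin{proof}
The module $D$ is generated by $D_\ell=A_\ell$. A homomorphism of degree $j\le0$ restricts to a map $\psi\colon A_\ell\to A_{\ell+j}\otimes L_{\ell+j}$ such that
\[
(u\otimes b)\psi(va)=(v\otimes b)\psi(ua)\qquad\text{for all }a\in A_{\ell-1},\ b\in B_1 .
\]
Since $L$ has no socle in degree $\ell+j$, we get $u\psi(va)=v\psi(ua)$ in the free $A$-module $A\otimes L_{\ell+j}$. Hence $v^\ell\psi(u^\ell)=u^\ell\psi(v^\ell)$, and $\psi$ is multiplication by an element of $A_j\otimes L_{\ell+j}$. Conversely, every element of $L_\ell$ gives a map $B(-\ell)\to L$ and so a map $D\to M$. This proves the first two claims.

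Take the exact sequence $0\to A(-\ell-1)^\ell\to A(-\ell)^{\ell+1}\to A_{\ge\ell}\to0$ and tensor its part of degree $i$ with $B_{i-\ell}$. We obtain
\[
0\to\Omega^\ell\to R(-\ell)^{\ell+1}\to D\to0,\qquad \Omega=\bigoplus_iA_{i-\ell-1}\otimes B_{i-\ell}.
\]
The module $\Omega$ is generated by $1\otimes s$ and $1\otimes t$. A map $\Omega\to M$ of degree zero sends them to elements $p,q\in A_{\ell+1}\otimes L_{\ell+1}$ with $tp=sq$. The Koszul complex $L_\ell\to L_{\ell+1}^2\to L_{\ell+2}$ is exact in the middle, because $\Tor_1^B(L,\kk)_{\ell+2}=0$. Hence $\dim\Hom_R(\Omega,M)_0\le(\ell+2)\dim L_\ell$. The long exact sequence now gives
\[
\dim\Ext^1_R(D,M)_0\le\bigl(\ell(\ell+2)-(\ell+1)^2+1\bigr)\dim L_\ell=0.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:tangent}
Let $L$ and $L'$ be pure, possibly with different numbers of generators. Write $M=\sigma L=F/K$ and $M'=\sigma L'$. Then $\Hom_R(M,M')_j=A_j\otimes\Hom_B(L,L')_j$. The map
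\[
\Hom_S(K,M')_j\to\Hom_R(M,M')_{j+2},\qquad \theta\mapsto\bigl(f\mapsto\theta(Qf)\bigr),
\]
is injective for $j<0$. For $j=0$ it is surjective, and its kernel $\Hom_R(K/QF,M')_0$ has dimension $2r\dim L'_\ell$.
\end{proposition}
\begin{proof}
A map $R\otimes V\to M'$ of degree $j$ is an element of $A_j\otimes\Hom(V,L'_j)$. As $A$ is a domain, it kills $A_\ell\otimes W$ exactly when each of its coefficients kills $W$. This is the first claim.

Put $\bar K=K/QF$. There are exact sequences of $R$-modules
\[
0\to M(-2)\xrightarrow{\,Q\,}K/QK\to\bar K\to0,\qquad 0\to\sigma(B(-2\ell))^r\to D^{2r}\to\bar K\to0 .
\]
By the first one, our map has kernel $\Hom_R(\bar K,M')_j$ and its cokernel embeds in $\Ext^1_R(\bar K,M')_j$. Since $M'_{2\ell}=0$, there are no nonzero maps $\sigma(B(-2\ell))\to M'$ of degree zero. The remaining claims follow from the second sequence and Lemma~\ref{lem:D}.
\end{proof}

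\begin{corollary}\label{cor:TNT}
Let $L$ be pure, and suppose that its endomorphisms of degree at most one are multiplications by elements of $B$. Then $\sigma L$ has trivial negative tangents.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:tangent}, for $j<0$ the space $\Hom_S(K,M)_j$ embeds in $R_{j+2}$. It therefore vanishes for $j\le-3$. For $j=-1$ it is spanned by the derivatives $\partial_i$, whose images are the linear forms $Q_i=\partial Q/\partial y_i$.

Suppose that some $\theta$ of degree $-2$ maps to $1$. By injectivity $Q_i\theta=\partial_i$, so the vector fields $Q_i\partial_j-Q_j\partial_i$ preserve $K$. They span $\mathfrak{so}(Q)=\mathfrak{sl}(A_1)\oplus\mathfrak{sl}(B_1)$. Hence $W\subset B_\ell\otimes V$ is stable under $\mathfrak{sl}(B_1)$, and $W=B_\ell\otimes V_1$ for a subspace $V_1\subset V$. As $L$ has finite length, $V_1=V$. This contradicts $\dim W=2r$.
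\end{proof}

\subsection{Leaving the cone}\label{ssec:leave}
Identify $R_2=A_2\otimes B_2$ with the complement of $\kk Q$ in $S_2$ that is invariant under the orthogonal group of $Q$. Let $H^\circ\subset H$ be the open subscheme where $R_2\otimes V\to M_2$ is bijective. Define a morphism
\[
\zeta\colon H^\circ\to R_2\otimes\End V
\]
by requiring that $Qw=\zeta(M)w$ in $M$ for all $w\in V$.

The scheme $\zeta^{-1}(0)$ parameterizes quotients killed by $Q$. By Proposition~\ref{prop:tangent}, its tangent space at $\sigma L$ has dimension $2r\dim L_\ell=\dim G$. The morphism $\sigma\colon G\to\zeta^{-1}(0)$ is injective. So its target is smooth of dimension $\dim G$ along the image, and $\sigma$ is an open immersion by Zariski's Main Theorem. We identify $G$ with its image, and from now on $C(Y)$ denotes the part of the normal cone that lies over $G$.

Consider the closed set of pairs
\[
\mathcal N=\{(L,\xi)\in G\times(R_2\otimes\End V)\ :\ \xi\in A_2\otimes\End_B(L)_2\}.
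\]
We write $\xi=u^2\phi_1+uv\,\phi_2+v^2\phi_3$ with $\phi_i\in B_2\otimes\End V$. Thus a point of $\mathcal N$ is a pure module with three endomorphisms of degree two.

\begin{lemma}\label{lem:cone}
For every irreducible closed $Y\subset H^\circ$ we have $C(Y)\subset\mathcal N$.
\end{lemma}
\begin{proof}
For $M=F/K$ in $H^\circ$, the matrix $\zeta(M)$ and multiplication by $Q$ induce the same map $F\to M$. So every multiple of $\zeta(M)$ preserves $K$. This is a closed condition on the pair consisting of a quotient and a matrix. Hence for $(L,\xi)\in C(Y)$ the matrix $\xi$ is an endomorphism of $\sigma L$, and Proposition~\ref{prop:tangent} applies.
\end{proof}

\begin{definition}
A pair $(L,\xi)\in\mathcal N$ is \emph{triangular} if there is a subspace $V''\subset V$ with $\xi V''=0$ and $\xi V\subset R_2\otimes V''$, such that the submodule $L''\subset L$ generated by $V''$ and the quotient $L'=L/L''$ are pure.
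\end{definition}

\begin{lemma}\label{lem:curve}
Let $(L,\xi)$ be triangular. There is a morphism $\gamma\colon\Aff^1\to H^\circ$ with $\gamma(0)=\sigma L$ and $\zeta(\gamma(\lambda))=\lambda\xi$. Moreover, each $M=\gamma(\lambda)$ satisfies
\begin{equation}\label{eq:ann}
\{q\in S_2\ :\ q^2M=0\}=\kk Q .
\end{equation}
\end{lemma}
\begin{proof}
Let $F''=S\otimes V''$ and $F'=F/F''$. Write $\sigma L=F/K$, $\sigma L'=F'/K'$ and $\sigma L''=F''/K''$. Then $K\cap F''=K''$, and $K$ maps onto $K'$. The matrix $\xi$ induces a map $\sigma L'\to\sigma L''$ of degree two. By Proposition~\ref{prop:tangent} it comes from a map $K'\to\sigma L''$ of degree zero. Composing with $K\to K'$, we get $\theta\colon K\to\sigma L''$ with $\theta(K'')=0$ and $\theta(Qw)=\xi w$ for $w\in V$. Put
\[
K_\lambda=\{\kappa-f\ :\ \kappa\in K,\ f\in F'',\ f+K''=\lambda\theta(\kappa)\}.
\]
This graded submodule meets $F''$ in $K''$ and maps onto $K'$. So $\gamma(\lambda)=F/K_\lambda$ is an extension of $\sigma L'$ by $\sigma L''$, and these quotients form a flat family in $H^\circ$. Since $Qw-\lambda\xi w\in K_\lambda$, we have $\zeta(\gamma(\lambda))=\lambda\xi$.

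An extension of $R$-modules is killed by $Q^2$. Conversely, $\sigma L'$ and $\sigma L''$ agree with free $R$-modules in degrees below $\ell$, and $\ell\ge5$. So $q^2M=0$ forces $q^2\in(Q)$, that is, $q\in\kk Q$.
\end{proof}

\section{Rigid representations and components of $\Quot_r^d$}\label{sec:transfer}

\subsection{Incidence quivers}
An \emph{incidence quiver} $\Gamma$ has a central vertex, some vertices called \emph{points} with one arrow to the centre, and some vertices called \emph{lines} with one arrow from the centre. It comes with a set of paths of length two, the \emph{incidences}, which must act as zero in every representation.

A \emph{deformation} of a representation, or of a module over a ring, is a lift of it that is free over $\kz$. The object is \emph{rigid} if every deformation is isomorphic to the constant one. It is a \emph{brick} if its endomorphisms are scalars. The next lemma is von Staudt's construction with matrix coordinates.

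\begin{lemma}\label{lem:staudt}
Let $\Lambda$ be a finitely presented ring. There are an incidence quiver $\Gamma$ and a fully faithful functor $N\mapsto\rho_N$ from finite-dimensional $\Lambda\otimes\kk$-modules to representations of $\Gamma$. The functor multiplies dimensions by a constant, commutes with automorphisms of $\kk$, and preserves rigidity.
\end{lemma}
\begin{proof}
After adding generators, we may present $\Lambda$ by a finite set of symbols including $0$ and $1$, with relations of the forms $a+b=c$ and $ab=c$. Let $a,b$ run over these symbols. The points of $\Gamma$ are the columns $(0,1,0)$, $(1,a,0)$ and $(a,b,1)$. The lines are the rows $(0,0,1)$, $(1,0,-a)$ and $(a,-1,b)$, which we call the line at infinity, $x=a$ and $y=ax+b$. We impose an incidence whenever a row annihilates a column in $\Lambda$. The representation $\rho_N$ has $N^3$ at the centre and $N$ at every other vertex, and its maps are these columns and rows.

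Call the points $(1,0,0)$, $(0,1,0)$, $(0,0,1)$, $(1,1,1)$ the frame. A morphism $\rho_N\to\rho_{N'}$ is determined by its central component. By the frame, this component is diagonal with three equal entries. By the points $(0,a,1)$, the entry is $\Lambda$-linear. So the functor is fully faithful.

A deformation of $\rho_N$ is determined by the images of its points and the kernels of its lines. A line containing two points that are independent modulo $z$ is their span, and dually. Choose coordinates in which the frame is constant. Then the line at infinity and the lines $x=0$ and $y=x$ are constant. The point $(0,a,1)$ lies on $x=0$, so it deforms to $(0,\tilde a,1)$ for a matrix $\tilde a$. Taking spans and intersections, we find successively that
\[
y=b,\quad (a,a,1),\quad x=a,\quad (a,b,1),\quad y=ax,\quad (1,a,0),\quad y=ax+b
\]
deform to the same expressions in $\tilde a$ and $\tilde b$. The frame gives $\tilde0=0$ and $\tilde1=1$. If $ab=c$ is a relation, then $(b,c,1)$ lies on $y=ax$, so $\tilde a\tilde b=\tilde c$. If $a+b=c$ is a relation, then $(b,c,1)$ lies on $y=x+a$, so $\tilde a+\tilde b=\tilde c$. Hence the deformation comes from a deformation of $N$.
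\end{proof}

For the rest of this section we fix an incidence quiver $\Gamma$ with $g$ vertices.

\subsection{Square-zero triples}
Triples of matrices with all products equal to zero are the modules over $\Pi=\kk[\varepsilon_1,\varepsilon_2,\varepsilon_3]/(\varepsilon_1,\varepsilon_2,\varepsilon_3)^2$. For such a module $E$ let $\rad E$ be the sum of the images of the three matrices. Define
\[
\bHom(E,E')=\Hom_\Pi(E,E')\big/\Hom_\kk(E/\rad E,\ \rad E').
\]
Composition of homomorphisms descends to these quotients.

We attach a $\Pi$-module $E_\rho$ to each representation $\rho$ of $\Gamma$, compare~\cite{Bre}. View $\rho$ as one vector space, on which the vertex idempotents and the arrows act by operators $g_1,\ldots,g_e$. On the space $\rho^{e+1}$ let $a=\diag(0,1,\ldots,e)$. Let $b$ be the block matrix with identities just above the diagonal, $g_1,\ldots,g_e$ just below it, and zeros elsewhere. A linear map intertwining both $a$ and $b$ is block diagonal with equal blocks, and this block is a morphism of representations. Let $E_\rho=\rho^{e+1}\oplus\rho^{e+1}$, where $\varepsilon_1,\varepsilon_2,\varepsilon_3$ map the first summand to the second by $1,a,b$ and kill the second. Then
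\[
\bHom(E_\rho,E_{\rho'})=\Hom(\rho,\rho').
\]
For a vertex $\alpha$, let $E_\alpha$ be the module attached to the indecomposable projective representation at $\alpha$. Then $\bHom(E_\alpha,E_\rho)=\rho_\alpha$. The space $\bHom(E_\beta,E_\alpha)$ is one-dimensional if $\alpha=\beta$ or if there is an arrow $\alpha\to\beta$. It is zero if $\alpha$ and $\beta$ are an incident point and line.

\begin{definition}
A $\Pi$-module $X$ \emph{carries} $\rho$ if it has indecomposable direct summands $X_*$ and $X_\alpha$, one for each vertex $\alpha$, with two properties:
\begin{enumerate}
\item $\bHom(X_\beta,X_\alpha)$ is one-dimensional for every arrow $\alpha\to\beta$;
\item the spaces $\bHom(X_\alpha,X_*)$, with arrows acting by composition with generators of the spaces in~(1), form a representation isomorphic to $\rho$.
\end{enumerate}
An element $\xi=u^2\phi_1+uv\,\phi_2+v^2\phi_3$ of $R_2\otimes\End V$ \emph{carries} $\rho$ if, for all but finitely many $p\in\PP^1$, the triple $(\phi_1(p),\phi_2(p),\phi_3(p))$ is a $\Pi$-module carrying $\rho$.
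\end{definition}

Since $\Gamma$ is a tree, the choice of generators in (2) does not matter. Both notions are constructible, so in the second one it suffices to check infinitely many $p$. The second notion is invariant under $\GL(A_1)\times\GL(B_1)$. By the Krull--Schmidt theorem, a module of dimension $r$ carries at most $r^{g+1}$ isomorphism classes of representations. The same bound follows for $\xi$.

\begin{lemma}\label{lem:triple}
Let $\rho$ be a rigid brick. Let $X_0$ be a $\Pi$-module which has $\kk$, $\Pi$, the dual $\Pi^\vee$, $E_\rho$ and all $E_\alpha$ among its direct summands. Let $X=(\phi_1,\phi_2,\phi_3)$ be any lift of $X_0$ to a triple of matrices over $\kz$. Suppose that every endomorphism of $X_0$ lifts to an endomorphism of $X$. Then, after subtracting scalars from the $\phi_i$, the following hold.
\begin{enumerate}
\item All products $\phi_i\phi_j$ vanish, and the common kernel of the $\phi_i$ has the same rank as for $X_0$.
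\item The module $X\otimes\KK$ carries $\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebra $\End X$ is finite over $\kz$ and reduces to $\End X_0$, so idempotents lift. Thus direct summands of $X_0$ lift to direct summands of $X$, which we mark with a tilde. All homomorphisms between summands lift too. Subtract scalars so that the $\phi_i$ act as zero on $\tilde\kk$.

Lifting maps from $\kk$, we see that the common kernel of the $\phi_i$ is a direct summand over $\kz$ that lifts the socle of $X_0$. Lifting maps to $\kk$, we see that the sum of their images has rank at most $\dim\rad X_0$. It surjects onto $\rad X_0$, so it is a direct summand over $\kz$ as well. Both statements pass to summands of $X$.

Let $w\in\tilde\Pi$ lift $1$. Then $\tilde\Pi$ is the direct sum of $\kz w$ and the common kernel. So there are $\kappa_j\in\kz$ with $\phi_i\phi_jw=\kappa_j\phi_iw$ for all $i,j$. By Nakayama's lemma, the images of $w$ under homomorphisms $\tilde\Pi\to X$ span $X$. Hence $\phi_i\phi_j=\kappa_j\phi_i$ on all of $X$. The same argument for the transposed triple, using the summand $\Pi^\vee$, gives $\phi_i\phi_j=\kappa'_i\phi_j$. The $\phi_i$ are linearly independent, so taking $i\ne j$ gives $\kappa_j=0$. This proves (1).

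For summands $\tilde E,\tilde E'$ of $X$, both $\Hom(\tilde E,\tilde E')$ and its submodule of maps $\tilde E/\rad\tilde E\to\rad\tilde E'$ are free and commute with base change to $\kk$ and to $\KK$. The submodule is saturated, so the same is true of the quotient $\bHom(\tilde E,\tilde E')$. In particular, over $\KK$ the modules $\tilde E_\alpha$ and $\tilde E_\rho$ have local endomorphism rings, so they are indecomposable.

The free modules $\bHom(\tilde E_\alpha,\tilde E_\rho)$ form a lift of $\rho$. This lift satisfies the incidence relations, because $\bHom(\tilde E_\beta,\tilde E_\alpha)=0$ for every incident pair. As $\rho$ is rigid, the lift is trivial. This proves (2).
\end{proof}

\subsection{Encoding a representation in a pure module}
We now build a pure module whose relations force the hypothesis of Lemma~\ref{lem:triple}.

\begin{proposition}\label{prop:encode}
There are constants $\ell$ and $C$, depending only on $\Gamma$, with the following property. For every rigid brick $\rho$ there are a space $V$ with $\dim\rho\le\dim V\le C\dim\rho$ and a pair $(L_0,\xi_0)\in\mathcal N$ such that:
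\begin{enumerate}
\item $\sigma L_0$ has trivial negative tangents;
\item every point of $\mathcal N$ near $(L_0,\xi_0)$ has the form $(L,\,h\cdot\mathrm{id}+\xi)$, where $h\in R_2$, the pair $(L,\xi)$ is triangular, and $\xi$ carries $\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{Step 1: the triple.} Let $m=\dim\rho$ and
\[
X'=E_\rho\oplus\Bigl(\Pi\oplus\Pi^\vee\oplus\bigoplus_\alpha E_\alpha\Bigr)^{m}.
\]
The radical $V_1$ of $X'$ equals its socle. Choose a complement $V_0$, so that the $\varepsilon_i$ become maps $V_0\to V_1$. Put $V=V_0\oplus V_1\oplus V_1$ and define $\xi_0$ by
\[
\phi^0_i(w_0,w_1,w_2)=(0,\ s^2\varepsilon_iw_0,\ t^2\varepsilon_iw_0).
\]
At $(s,t)=(1,0)$ this triple is $X_0=X'\oplus\kk^{\dim V_1}$, and at every other point of $\PP^1$ it is isomorphic to $X_0$. More precisely, let $\eta(w_0,w_1,w_2)=(w_0,w_1,w_2+(t/s)^2w_1)$. On the chart $s\ne0$ we have
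\begin{equation}\label{eq:eta}
\phi_i^0=s^2\,\eta\,\varepsilon_i\,\eta^{-1},
\end{equation}
where $\varepsilon_i$ now denotes the action on $X_0$.

The algebra $\End X_0$ is generated by a number $k$ of elements that depends only on $\Gamma$. To see this, note that apart from $E_\rho$ the summands of $X_0$ come from a fixed finite list, and each occurs at least $m$ times. For each $E$ on the list take two generators of the matrix algebra acting on the copies of $E$. For each pair $E,E'$ on the list take a basis of $\Hom(E,E')$, placed between the first copies. Since $\dim\Hom(E,E_\rho)=O(m)$, boundedly many maps $E^m\to E_\rho$ have components that span this space. The same holds for $\Hom(E_\rho,E)$. Finally, $\End E_\rho$ is spanned by the identity and by maps that factor through $\kk$.

Let $\bar\tau_1,\ldots,\bar\tau_k$ be such generators and put $\tau_a=s^4\eta\,\bar\tau_a\eta^{-1}\in B_4\otimes\End V$. These matrices commute with the $\phi_i^0$, and at the generic point of $\PP^1$ they generate the whole centralizer of the triple.

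\smallskip
\textbf{Step 2: the module.} Let $\ell=11k+11$ and $\mu_a=s^{\ell-4-11a}t^{11a}$. Put
\[
T_1=s^\ell+\sum_{a=1}^k\mu_a\tau_a,\qquad T^0=(T_1,t^\ell)\in B_\ell\otimes\Hom(V^2,V).
\]
The cokernel $L_0$ of $T^0$ is pure by Example~\ref{ex:pure}. The $\phi^0_i$ commute with $T_1$, so $(L_0,\xi_0)\in\mathcal N$.

Let $e\in B_j\otimes\End V$ be an endomorphism of $L_0$ with $j\le1$. Then $eT_1=T_1e'+t^\ell e''$ for some matrices $e',e''$ of degree $j$, that is,
\[
s^\ell(e-e')+\sum_a\mu_a(e\tau_a-\tau_ae')-t^\ell e''=0 .
\]
The $k+2$ terms involve disjoint ranges of exponents of $t$, so each of them vanishes. Thus $e$ commutes with all $\tau_a$. Since $\Pi$ is a summand of $X_0$, the centralizer of $\End X_0$ is the image of $\Pi$. Therefore $e=c_0+\sum c_i\phi_i^0$, where $c_1,c_2,c_3$ are homogeneous rational functions of degree $j-2<0$. They have no poles, because $1,\phi^0_1,\phi^0_2,\phi^0_3$ are independent at every point of $\PP^1$. So they vanish, $e$ is a scalar, and (1) follows from Corollary~\ref{cor:TNT}.

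\smallskip
\textbf{Step 3: endomorphisms lift along arcs.} The condition in (2) is constructible, so by \S\ref{ssec:arcs} it suffices to check it on a $\kz$-point of $\mathcal N$ centred at $(L_0,\xi_0)$. Such a point gives lifts $T$ of $T^0$ and $\phi_i$ of $\phi_i^0$ with
\[
\phi_iT=T\psi_i
\]
for unique $\psi_i\in B_2\otimes\End(V^2)\otimes\kz$. By uniqueness, $\psi_i$ reduces to $\phi_i^0\oplus\phi_i^0$. Consider the map of vector bundles on $\PP^1_{\kz}$
\[
\Delta\colon\Hom(V^2,V)\otimes\OO\to\Hom(V^2,V)^3\otimes\OO(2),\qquad\tau\mapsto(\phi_i\tau-\tau\psi_i)_{i}.
\]
We claim that $\Delta$ has constant rank.

Its reduction $\Delta_0$ modulo $z$ has constant rank by Step 1. So $\mathcal E=\ker\Delta_0$ and $\mathcal G=\operatorname{coker}\Delta_0$ are vector bundles on $\PP^1$. Moreover, $\mathcal G$ embeds as a sheaf in a direct sum of copies of $\OO(6)$. Indeed, let $\chi$ be a functional on $\Hom(V^2,V)^3$ that kills the image of $\Delta_0$ at $(1,0)$. By~\eqref{eq:eta}, the rule
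\[
(\beta_i)_i\mapsto\chi\bigl((s^4\eta^{-1}\beta_i(\eta\oplus\eta))_i\bigr)
\]
defines a map $\mathcal G\to\OO(6)$, and these maps are jointly injective on the chart $s\ne0$.

Suppose that the claim fails. Near any point of the closed fibre, row and column operations bring $\Delta$ to the block form $\diag(1,z^n\Delta')$, where $n\ge1$ and $\Delta'$ is nonzero modulo $z$. The integer $n$ is the $z$-adic order of the minors of $\Delta$ of size $\operatorname{rank}\Delta_0+1$, so it does not depend on the point. A local section $\tau$ of $\mathcal E$ has a lift $\tilde\tau$ with $\Delta\tilde\tau\equiv0\pmod{z^n}$. Let $o(\tau)$ be the class of $z^{-n}\Delta\tilde\tau$ in $\mathcal G$. In the block form, $o$ is the reduction of $\Delta'$. So $o\colon\mathcal E\to\mathcal G$ is a well-defined nonzero map of bundles. Furthermore, $o(\tau)=0$ exactly when $\tau$ lifts locally to a map intertwining $\psi$ and $\phi$ modulo $z^{n+1}$.

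Let $\pi_1,\pi_2\colon V^2\to V$ be the projections. Since $\Delta T=0$, we have
\[
0=o(T^0)=s^\ell\,o(\pi_1)+\sum_a\mu_a\,o(\tau_a\pi_1)+t^\ell\,o(\pi_2).
\]
Through the embedding of $\mathcal G$, the $o(\pi_i)$ are tuples of forms of degree $6$, and the $o(\tau_a\pi_1)$ are tuples of forms of degree $10$. Again the terms involve disjoint ranges of exponents of $t$, so all of them vanish.

Now work modulo $z^{n+1}$ at the generic point of the closed fibre. Lifts of $\pi_1$ and $\pi_2$ give an isomorphism $(V^2,\psi)\simeq(V,\phi)^2$. Using it, the lifts of the $\tau_a\pi_1$ give lifts of the $\tau_a$ to endomorphisms of $(V,\phi)$. The $\tau_a$ generate the centralizer, so every section of $\mathcal E$ lifts. Then $o=0$, a contradiction. This proves the claim.

Restrict $\Delta$ to the constant $\kz$-point given by $p\in\PP^1(\kk)$. By the claim, every element of the kernel modulo $z$ lifts to the kernel. As above we conclude that
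\begin{equation}\label{eq:double}
(V^2,\psi(p))\simeq(V,\phi(p))^2,
\end{equation}
and that every endomorphism of $(V,\phi^0(p))\simeq X_0$ lifts to $(V,\phi(p))$.

\smallskip
\textbf{Step 4: conclusion.} Subtract the form $\operatorname{tr}(\phi_i)/r$ from both $\phi_i$ and $\psi_i$. This accounts for the term $h\cdot\mathrm{id}$. Lemma~\ref{lem:triple} applies at every $p\in\PP^1(\kk)$, and no further scalars are needed because the traces vanish. These are infinitely many points, so $\xi=u^2\phi_1+uv\,\phi_2+v^2\phi_3$ carries $\rho$ over $\KK$, and the products $\phi_i\phi_j$ vanish identically.

For the same reason, the map $(\phi_1,\phi_2,\phi_3)\colon V\otimes\OO\to V^3\otimes\OO(2)$ has rank at most $\dim V_0$. It has exactly this rank along the closed fibre, hence everywhere. Its kernel is a subbundle of a trivial bundle, and it has degree zero because on the closed fibre it equals $(V_1\oplus V_1)\otimes\OO$. So the kernel is constant, given by a lift $V''$ of $V_1\oplus V_1$. We have $\xi V''=0$, and $\xi V\subset R_2\otimes V''$ because the products vanish.

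By~\eqref{eq:double}, the same argument shows that the common kernel of the $\psi_i$ is given by a lift of $(V_1\oplus V_1)^2$. The matrix $T$ maps this lift into $B_\ell\otimes V''$, so $T$ is block triangular. Modulo $z$ its two diagonal blocks are as in Example~\ref{ex:pure}. Hence over $\KK$ their cokernels $L''$ and $L'$ are pure. In the exact sequence $L''\to L\to L'\to0$ the dimensions add up, so $L''\to L$ is injective. Thus $(L,\xi)$ is triangular.
\end{proof}

\subsection{The resulting components}

\begin{theorem}\label{thm:transfer}
Let $\rho$ be a rigid brick with at least $\nu$ pairwise nonisomorphic conjugates. Let $\ell$ and $V$ be as in Proposition~\ref{prop:encode}, and put $r=\dim V$ and $d=\ell^3r$. Then $\Quot_r^d(\Aff^4)$ has an elementary component with at least $\nu/(2r^{g+1})$ conjugates.
\end{theorem}

\begin{proof}
For any representation $\rho'$, consider the modules $M\in H^\circ$ that satisfy~\eqref{eq:ann} and for which $\zeta(M)$ carries $\rho'$. Let $\mathcal M_{\rho'}\subset H$ be the union of their orbits under linear coordinate changes $\GL_4$. This set is constructible, and $\omega(\mathcal M_{\rho'})=\mathcal M_{\omega(\rho')}$ for every automorphism $\omega$ of $\kk$.

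\emph{A component of $H$ lies in $\overline{\mathcal M_{\rho'}}$ for at most $2r^{g+1}$ isomorphism classes $\rho'$.} Suppose that two modules satisfying~\eqref{eq:ann} differ by an element of $\GL_4$. Then this element stabilizes the line $\kk Q$. The stabilizer has two connected components, and its identity component is the image of $\GL(A_1)\times\GL(B_1)$. The map $\zeta$ is equivariant for the stabilizer up to a scalar. So a point of $H$ lies in at most $2r^{g+1}$ of the sets $\mathcal M_{\rho'}$. If a component of $H$ lies in $\overline{\mathcal M_{\rho'}}$, then a dense open subset of it lies in $\mathcal M_{\rho'}$. The assertion follows.

\emph{Some component $Y$ of $H$ through $\sigma L_0$ lies in $\overline{\mathcal M_\rho}$.} Let $Y_1,Y_2,\ldots$ be the finitely many components of $\overline{\mathcal M_\rho}\cap H^\circ$. Take a point $(L,h\cdot\mathrm{id}+\xi)$ as in Proposition~\ref{prop:encode}(2), and let $\gamma$ be the curve attached to $(L,\xi)$ by Lemma~\ref{lem:curve}. Since $Q$ is nondegenerate, there is a curve $g_\lambda$ in $\GL_4$ with $g_0=1$ and $g_\lambda Q=Q-\lambda h+O(\lambda^2)$. Then $g_\lambda\gamma(\lambda)\in\mathcal M_\rho$ for $\lambda\ne0$, and
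\[
\zeta(g_\lambda\gamma(\lambda))=\lambda(h\cdot\mathrm{id}+\xi)+O(\lambda^2).
\]
So our point lies in one of the cones $C(Y_j)$.

Let $\mathcal N^\circ$ be a component of $\mathcal N$ through $(L_0,\xi_0)$. By the above, the cones $C(Y_j)$ cover a dense open subset of it, so $\mathcal N^\circ\subset C(Y_j)$ for some $j$. Let $Y'$ be a component of $H^\circ$ containing $Y_j$. By Lemma~\ref{lem:cone},
\[
\mathcal N^\circ\subset C(Y_j)\subset C(Y')\subset\mathcal N .
\]
Thus $\mathcal N^\circ$ is a component of both cones, and $\dim Y_j=\dim\mathcal N^\circ=\dim Y'$. Hence $Y_j=Y'$. Its closure $Y$ is a component of $H$, and it contains $\sigma L_0$ because $(L_0,\xi_0)\in C(Y_j)$.

For every $\omega$ the component $\omega(Y)$ lies in $\overline{\mathcal M_{\omega(\rho)}}$. So $Y$ has at least $\nu/(2r^{g+1})$ conjugates. We conclude by Proposition~\ref{prop:encode}(1) and Lemma~\ref{lem:BB}.
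\end{proof}

\section{Results for large degree}\label{sec:many}

\subsection{A ring with many rigid modules}
Matrix equations cannot square the entries of a matrix one by one. After a suitable rescaling, however, each entry of a matrix product is dominated $3$-adically by a single term, and this is enough.

\begin{proposition}\label{prop:ring}
There is a finitely presented ring $\Lambda$ such that for every $m\ge2$ the algebra $\Lambda\otimes\kk$ has a rigid simple module of dimension $m$ with at least $2^{m^2-1}$ pairwise nonisomorphic conjugates.
\end{proposition}

\begin{proof}
We list the generators and relations of $\Lambda$ together with their action on a space with basis $v_0,\ldots,v_{m-1}$. The relations do not depend on $m$.

The first generators $e,f,h$ satisfy the relations of $\mathfrak{sl}_2$. They act irreducibly, with $h$ diagonal and $fv_i=v_{i+1}$ for $i<m-1$. The next ten are given in the table.
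\begin{center}
\begin{tabular}{@{}lll@{}}
Generator & Action & Relations\\ \midrule
$p$ & projection onto $\kk v_0$ & $p^2=p$, \ $ph=hp$\\
$p'$ & projection onto $\kk v_{m-1}$ & $p'^2=p'$, \ $p'h=hp'$\\
$J$ & $(1-f)^{-1}$ & $(1-f)J=1$\\
$w$ & $v_{m-1}\mapsto v_0$, other $v_i\mapsto0$ & $w=pwp'$, \ $wJp=p$\\
$D$ & $\diag(9^i)$ & $Dp=p$, \ $Df=9fD$\\
$q$ & the scalar $9^m$ & $qp=9wDJp$, \ $qf=fq$\\
$D_0$ & $\diag(3^{i^2})$ & $D_0p=p$, \ $D_0f=3fDD_0$\\
$D_1$ & $\diag(3^{(i+m)^2})$ & $D_1p=3wDD_0Jp$, \ $D_1f=3qfDD_1$\\
$E$ & $\diag(9^{-im})$ & $Ep=p$, \ $qEf=fE$\\
$U$ & $(9^{-ik})_{i,k}$ & $Up=Jp$, \ $DUf=U(1-p')$
\end{tabular}
\end{center}
In any deformation we may assume that $e,f,h$ are constant, by Whitehead's lemma. Then $p$ and $p'$ are diagonal idempotents, so they are constant. Each later generator in the table is determined by its relations and the earlier generators. For the last six, the first relation gives the value on $v_0$, and the second gives the value on $v_{i+1}$ from that on $v_i$. So all of them are constant.

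Finally, we add two generators $X,Y$. With the abbreviations
\[
X\star Y=XD_0Y+EXD_1YE,\qquad X^+=DXf+EDfXw-w,
\]
the last two relations are
\begin{equation}\label{eq:system}
U\star Y=X\star U,\qquad X\star Y=X^+\star U .
\end{equation}

To solve them write $X_{ik}=9^{-ik}x_{ik}$, and similarly for $Y$ and $X^+$. In these coordinates all entries of $U$ equal $1$. A direct computation gives
\[
x^+_{ik}=x_{i,k+1}\ \ (k<m-1),\qquad x^+_{i,m-1}=x_{i-1,0}\ \ (i>0),\qquad x^+_{0,m-1}=-1 .
\]
So the unknowns $x_{ik}$ form a single chain of length $m^2$ that starts at $x_{m-1,0}$. Each $x^+_{ik}$ is the successor of $x_{ik}$, and the successor of the last unknown is $-1$. Writing $\bar k$ for $k$ modulo $m$, we also have
\[
3^{(i+j)^2}(X\star Y)_{ij}=\sum_{k=0}^{2m-1}3^{(k-i-j)^2}x_{i\bar k}\,y_{\bar kj}\ \equiv\ x_{i,\overline{i+j}}\;y_{\overline{i+j},j}\pmod3 .
\]
After this rescaling, \eqref{eq:system} is a system of $2m^2$ equations with integer coefficients in $2m^2$ unknowns. Modulo $3$ it is equivalent to
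\[
y_{\overline{i+j},j}=x_{i,\overline{i+j}},\qquad x_{ik}^2=x^+_{ik}.
\]
These equations define the scheme $\operatorname{Spec}\mathbb F_3[x]/(x^{2^{m^2}}+1)$, where $x=x_{m-1,0}$. It is \'etale over $\mathbb F_3$, so the Jacobian of the system is invertible at its points. The residue degree of each point is the order of $3$ modulo $2^{m^2+1}$, which is $2^{m^2-1}$.

By Hensel's lemma such a point lifts to an unramified extension of $\mathbb Z_3$. The lift is a solution of a system over $\mathbb Q$ with invertible Jacobian, so its coordinates are algebraic. They generate a number field with a prime of residue degree at least $2^{m^2-1}$. Embedding this field in $\kk$, we obtain a solution with at least $2^{m^2-1}$ conjugates.

The resulting module is simple, since it is simple over $\mathfrak{sl}_2$. It is rigid, because the invertible Jacobian forces $X$ and $Y$ to be constant once the other generators are. An isomorphism between two of its conjugates commutes with $e,f,h$, so it is a scalar and the two solutions coincide.
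\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Apply Lemma~\ref{lem:staudt} to the ring of Proposition~\ref{prop:ring}. We get one incidence quiver which has, for every $m\ge2$, a rigid brick of dimension proportional to $m$ with at least $2^{m^2-1}$ pairwise nonisomorphic conjugates. By Theorem~\ref{thm:transfer} and \S\ref{ssec:comp}, there is a constant $C$ with the following property. For every $m\ge2$ there is an elementary component $Z_m$ of $C_4(\MM_{d_m})$, where $m\le d_m\le Cm$, whose number of conjugates is at least
\[
\frac{2^{m^2-2}}{(Cm)^{g+1}} .
\]
For large $m$ this exceeds $2^{m^2/2}$, which proves the statement about elementary components.

Given a large $d$, put $m=\lfloor d/C\rfloor$ and concatenate $Z_m$ with $d-d_m$ copies of $C_4(\MM_1)$. A general module in the resulting component has exactly one local summand of degree greater than one, and this summand is a general member of $Z_m$. So the concatenation determines $Z_m$, and it has at least $2^{m^2/2}$ conjugates.
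\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A} and Corollary~\ref{cor:quot}]
The upper bounds follow from Lemma~\ref{lem:easy} and \S\ref{ssec:comp}. By the same lemma it suffices to prove the lower bounds for $n=4$. Theorem~\ref{thm:B} gives $\nu(4,d)\ge2^{cd^2}$ for large $d$. Since $\nu(4,d)\ge2$ for $d\ge4$ by~\cite{Gur}, the inequality holds for all $d\ge4$ after decreasing $c$.

For the corollary, repeat the concatenation above with $m=\lfloor\min(r,d)/C\rfloor$. Every local summand of a general module then has degree at most $r$, so the module has at most $r$ generators. Hence this component and all its conjugates give components of $\Quot_r^d(\Aff^4)$.
\end{proof}

\end{document}
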